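\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\topo}{top}

\title{Property (T) and the automorphism group of a shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

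\begin{abstract}
We show that an infinite group of automorphisms of a one dimensional shift can have property (T) only if it acts on a part of the shift carrying entropy. For any such group there is a probability measure, invariant under both the group and the shift, that has positive entropy and for which almost every orbit of the group is infinite. In particular, a lattice in a simple Lie group of higher rank, uniform or not, acts on a zero entropy shift through a finite quotient. We also show that the automorphism group of every minimal shift is sofic, with no hypothesis on entropy, and that every infinite Kazhdan group of shift automorphisms has an infinite sofic quotient.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\sigma)$ be a one dimensional shift over a finite alphabet, and let $\Aut(X)$ be the countable group of homeomorphisms of $X$ commuting with $\sigma$. When $X$ is a full shift, this group contains all finite groups, free groups, and many others (see~\cite{H,BLR,KR}). Cyr, Franks, and Kra~\cite{CFK} ask which groups fail to embed in groups of this form, and they point to lattices in Lie groups as natural groups to test. This is a symbolic version of the Zimmer program, in which entropy takes the place of dimension.

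The approach to lattices so far has been through distortion. Cyr, Franks, Kra, and Petite~\cite{CFKP} show that if $X$ has zero entropy, then an automorphism whose powers have logarithmic word length has finite order. This excludes $\SL(3,\Z)$, but it says nothing about uniform lattices, in which no element of infinite order is distorted. Callard and Salo~\cite{CS} note that this was the only restriction known for general shifts of zero entropy, and that none was known for general minimal shifts. When both hypotheses hold, Frisch and Tamuz~\cite{FT} show that $\Aut(X)$ is sofic, and under a stronger bound on complexity Cyr and Kra~\cite{CK} show that it is amenable.

We use property (T) in place of distortion, and we make no assumption on the shift. Our main result, Theorem~\ref{thm: main}, states that \emph{if $\Gamma$ is an infinite subgroup of $\Aut(X)$ with property (T), then there is a probability measure $\mu$, invariant under $\Gamma$ and $\sigma$, such that almost every $\Gamma$-orbit is infinite and}
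\[
A(S)\,h_\mu(\sigma)\ \ge\ c(\kappa)\ >\ 0.
\]
Here $S$ is a generating set with Kazhdan constant $\kappa$, and $A(S)$ is the asymptotic spread of~\cite{CFK}, extended from one automorphism to a finite set. The constant $c(\kappa)$ depends on neither the shift nor its alphabet. The product of spread and entropy appears in~\cite{CFK} as an upper bound for the entropy of an automorphism, and property (T) bounds it from below.

It follows that \emph{the automorphism group of a zero entropy shift has no infinite subgroup with property (T)}. This covers every lattice in a simple Lie group of higher rank or in $\mathrm{Sp}(n,1)$, $n\geq2$. The theorem also applies to some actions on shifts of positive entropy: for example, no infinite group of reversible Turing machines has property (T). These consequences are given in \S\ref{sec:consequences}.

The main difficulty is that a group can act faithfully while changing each sequence at a sparse set of places, so that no invariant measure sees the action. A free group does this by writing a reduced word on the tape (Example~\ref{ex: stack}). In \S\ref{sec:sparse} we show that a Kazhdan group cannot. Roughly speaking, as a sparse disturbance crosses an interval it must leave behind a record of the generators that were applied, while property (T), applied to an infinite invariant measure, shows that no record is left. Producing an invariant measure that detects the growth of an action is also a central step in the work of Brown, Fisher, and Hurtado~\cite{BFH} on Zimmer's conjecture, although our methods are different.

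In \S\ref{sec:sofic} we turn invariant measures into an algebraic restriction. We show that \emph{the automorphism group of every minimal shift is sofic}, removing the entropy hypothesis from the theorem of Frisch and Tamuz. Together with the main result, the same argument shows that \emph{every infinite Kazhdan subgroup of the automorphism group of any shift has an infinite sofic quotient}.

We do not decide whether $\SL(3,\Z)$ embeds in the automorphism group of some shift of positive entropy. Property (T) alone cannot settle this, since $\SL(3,\F_2[t])$ acts faithfully on a full shift.

\section{Background}

\subsection{Shift systems and automorphisms}
Let $\Sigma$ be a finite alphabet, and define $\sigma$ on $\Sigma^\Z$ by $(\sigma x)[i]=x[i+1]$. A \emph{shift} is a nonempty closed set $X\subset\Sigma^\Z$ with $\sigma X=X$. We write $x[I]$ for the restriction of $x$ to an interval $I\subset\Z$, and $\CL(X)$ for the set of finite words occurring in points of $X$. By the Curtis-Hedlund-Lyndon Theorem~\cite{H}, for each $g\in\Aut(X)$ there is a least $R$, the \emph{range} of $g$, such that $x[-R,R]$ determines $(gx)[0]$. All group actions on shifts are by automorphisms.

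\begin{defn}
Let $S\subset\Aut(X)$ be a finite set containing the identity. Let $\ell(n,S)$ be the least length of an interval $J\ni0$ such that $x[J]$ determines $(gx)[0]$ for every $g\in S^n$. This sequence is subadditive, and the \emph{asymptotic spread} of $S$ is
\[
A(S)=\lim_{n\to\infty}\frac{\ell(n,S)}{n}<\infty.
\]
\end{defn}

If the elements of $S$ have range at most $R\geq1$, then they have range at most $1$ on $(X,\sigma^R)$, viewed as a shift whose letters are words of length $R$. We refer to this as \emph{recoding}.

\subsection{Entropy}
Let $\CP_I$ be the partition of $X$ according to $x[I]$, and write $\CP_i=\CP_{\{i\}}$. We use the standard properties of entropy $H$ and mutual information $\mathrm I$. If $\mu$ is a $\sigma$-invariant probability measure, set $H_\mu(n)=H_\mu(\CP_{[1,n]})$. Both $H_\mu(n)/n$ and $H_\mu(n+1)-H_\mu(n)$ decrease to $h_\mu(\sigma)$, and $h_\mu(\sigma)\le h_{\topo}(\sigma)$. If $g\in\Aut(X)$, then $g\mu$ has the same entropy as $\mu$.

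\subsection{Property (T)}
We refer to~\cite{BHV} for the facts in this subsection. Generating sets are always finite and symmetric and contain the identity $e$. A group $\Gamma$ has \emph{property (T)}, or is a \emph{Kazhdan group}, if it has a generating set $S$ and a \emph{Kazhdan constant} $\kappa>0$ such that
\begin{equation}\label{eq: T}
\kappa\,\|\xi-\bar\xi\|\le\max_{s\in S}\|s\xi-\xi\|
\end{equation}
for every vector $\xi$ in every unitary representation, where $\bar\xi$ is the projection of $\xi$ to the invariant vectors. Consequently there is $\theta<1$ such that $|S|^{-1}\sum_{s\in S}s$ has norm at most $\theta$ in every unitary representation without nonzero invariant vectors. Property (T) passes to quotients and to subgroups of finite index.

We use two further facts about a Kazhdan group. Every $1$-cocycle with values in a unitary representation is a coboundary (Delorme's Theorem). For any action on a compact metric space, the ergodic measures form a closed subset of the invariant probability measures (Glasner and Weiss~\cite{GW}).

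\section{The spacetime of a group of automorphisms}\label{sec:spacetime}

In this section and the next, $\Gamma$ is a group with generating set $S$ acting on a shift $X$, and each element of $S$ has range at most $1$. We explore the spacetime $(g,i)\mapsto(gx)[i]$ of a point $x$ along a random path. Thus $s_1,s_2,\dots$ are independent and uniform in $S$, and
\[
x_k=s_k\cdots s_1x .
\]

\subsection{Active sites}

\begin{defn}
A site $i\in\Z$ is \emph{active} in $x$ if $(sx)[i]\ne x[i]$ for some $s\in S$. This depends only on $x[i-1,i+1]$. For $L\ge0$, let $K_L$ be the clopen set of points with an active site in $[-L,L]$.
\end{defn}

\begin{lemma}\label{lem: active}
For $s\in S$, each active site of $sx$ is within distance $1$ of an active site of $x$, and conversely. If $g\in S^r$ and $x$ has no active site within distance $r$ of $i$, then $(gx)[i]=x[i]$.
\end{lemma}

\begin{proof}
If $x$ has no active site in $[i-1,i+1]$, then $sx$ agrees with $x$ there, and so $i$ is not active in $sx$. The converse follows since $S$ is symmetric, and the last statement follows by induction on $r$.
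\end{proof}

\begin{ex}\label{ex: stack}
Let $X$ be the smallest shift containing the sequences $\cdots000\,u\,111\cdots$, where $u$ is a reduced word in the generators of a free group. The free group acts faithfully on $X$: an element $g$ replaces $u$ by the reduced form of $ug^{-1}$, keeping the left end in place. Every point has at most two active sites, and every $\sigma$-invariant probability measure is concentrated on points fixed by the group.
\end{ex}

\subsection{Stationary measures}
A probability measure $\mu$ is \emph{stationary} if $\mu=|S|^{-1}\sum_{s\in S}s\mu$. The next lemma is an instance of the principle, going back to Furstenberg~\cite{F}, that a stationary measure which retains no information about the random walk is invariant. We use it only as a tool. For work on measures invariant under automorphisms, see~\cite{FT,CCKP}.

\begin{lemma}\label{lem: stationary}
A $\sigma$-invariant stationary measure is $\Gamma$-invariant.
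\end{lemma}

\begin{proof}
Let $x$ have such a law $\mu$ and be independent of the walk, so that every $x_k$ has law $\mu$. Fix $w$ and let $\iota=\mathrm I(s_1;x_1[-w,w])$. Let $Y=x_m[-m-w,m+w]$, a word of length $n=2m+2w+1$. Given $s_{k+1},\dots,s_m$, the word $Y$ determines $x_k[-w,w]$. The pair $(s_k,x_k)$ is independent of these later steps and has the law of $(s_1,x_1)$. Hence
\[
\mathrm I(s_1,\dots,s_m;Y)=\sum_{k=1}^m\mathrm I(s_k;Y\mid s_{k+1},\dots,s_m)\ge m\iota .
\]
On the other hand, $H_{g\mu}(n)\ge nh_\mu(\sigma)$ for all $g\in\Gamma$, and so the left side is at most $H_\mu(n)-nh_\mu(\sigma)=o(m)$. Thus $\iota=0$ for every $w$. This means that the measures $s\mu$, $s\in S$, coincide, and one of them is $\mu$.
\end{proof}

\section{Sparse actions of Kazhdan groups}\label{sec:sparse}

The main result of this section is Theorem~\ref{thm: sparse}, which shows that a nontrivial action of a Kazhdan group is seen by some invariant measure.

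{\bf Standing assumption}: Throughout this section, $\Gamma$ has property (T), and
\begin{equation}\label{eq: star}
\text{every $\Gamma$-invariant probability measure is concentrated on $\Gamma$-fixed points.}
\end{equation}

Suppose that $m$ is a $\sigma$-finite, $\Gamma$-invariant measure giving no mass to the fixed points. Then $L^2(m)$ has no nonzero invariant vector $f$, since a multiple of $|f|^2m$ would contradict~\eqref{eq: star}. We use this observation twice.

\subsection{Activity confined to an interval}
For $u\in\CL(X)$ and $s\in S$, let $s\cdot u$ be the word obtained by keeping the first and last letters of $u$ and applying the block code of $s$ at the other sites. A site of $u$ is \emph{active} if some $s\cdot u$ differs from $u$ there. For $w\ge3$, let $\CW_w$ be the set of words in $\CL(X)$ which have an active site, and all of whose active sites are at distance at least $w$ from both ends.

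Let $T_s$ be the partial map $u\mapsto s\cdot u$, defined when both words lie in $\CW_w$. It changes neither the first two nor the last two letters, and so it is injective with inverse $T_{s^{-1}}$. We view $T_s$ as a partial isometry of $\ell^2(\CW_w)$ and set $M_w=|S|^{-1}\sum_{s\in S}T_s$. This operator is self-adjoint and has nonnegative entries.

\begin{lemma}\label{lem: gap}
There exist $w\ge3$ and $\alpha>0$ such that $\|M_w\|\le e^{-\alpha}$.
\end{lemma}

\begin{proof}
If not, there are unit vectors $f_w\ge0$ with $\langle M_wf_w,f_w\rangle\to1$. Then $\|T_sf_w-f_w\|_2\to0$, and so the probability vectors $p_w=f_w^2$ satisfy $\|T_sp_w-p_w\|_1\to0$ for all $s\in S$.

For $x\in K_0$, let $j_s(x)$ be the least active site of $sx$ in $[-1,1]$, and set $s*x=\sigma^{j_s(x)}sx$. This defines a continuous map of $K_0$ to itself. For $u\in\CW_w$, choose a point $\pi(u)\in X$ containing $u$, with the leftmost active site of $u$ at the origin. If $T_su$ is defined, then by Lemma~\ref{lem: active} its leftmost active site is at $j_s(\pi(u))$, and so $\pi(T_su)$ and $s*\pi(u)$ agree on $[-w+2,w-2]$. Therefore any limit point $\nu$ of the measures $\pi p_w$ is invariant under each map $x\mapsto s*x$. It is concentrated on the set $Z$ of points whose least active site is $0$, and each of these maps is a bijection of $Z$.

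The sets $\sigma^nZ$ are disjoint, and $s(\sigma^nx)=\sigma^{n-j_s(x)}(s*x)$ for $x\in Z$. Hence $m=\sum_{n\in\Z}\sigma^n\nu$ is $\Gamma$-invariant, and it gives no mass to fixed points. The set $Z_n=\sigma Z\cup\dots\cup\sigma^nZ$ satisfies $m(Z_n)=n$ and $m(sZ_n\triangle Z_n)\le4$. As $L^2(m)$ has no nonzero invariant vector, this contradicts~\eqref{eq: T} for large $n$.
\end{proof}

We fix $w$ and $\alpha$ for the rest of the section. Given a finite interval $I$, call a time $k$ \emph{disturbed} if $x_k$ has an active site within distance $w$ of an endpoint of $I$. Call it \emph{busy} if it is not disturbed and $x_k$ has an active site in $I$. Let $D$ and $B$ be the numbers of disturbed and busy times in $[0,T)$.

\begin{lemma}\label{lem: record}
For every $x\in X$, word $v$, and $\beta>0$,
\begin{equation}\label{eq: record}
\E\big(e^{\alpha B-\beta D}\,\one_{\{x_T[I]=v\}}\big)\le\exp\big(|\Sigma|^2e^{-\beta}T\big).
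\end{equation}
Consequently,
\begin{equation}\label{eq: capacity}
\alpha\,\E B\le|I|\log|\Sigma|+\beta\,\E D+|\Sigma|^2e^{-\beta}T .
\end{equation}
\end{lemma}

\begin{proof}
We define three matrices indexed by the words in $\CL(X)$ of length $|I|$. Let $M$ be the restriction of $M_w$, extended by zero. Let $M'$ be the projection to the words with no active site. Let $M''(u',u)$ be the proportion of $s\in S$ for which some $y\in X$ has $y[I]=u$ and $(sy)[I]=u'$. Given $s$, each of $u,u'$ determines all but two letters of the other. Thus the row and column sums of $M''$, and hence its norm, are at most $|\Sigma|^2$. Since $M$ and $M'$ act on orthogonal subspaces, the matrix $N=e^\alpha M+M'+e^{-\beta}M''$ has norm at most $1+|\Sigma|^2e^{-\beta}$.

If $k$ is busy, then by Lemma~\ref{lem: active} both $x_k[I]$ and $x_{k+1}[I]$ lie in $\CW_w$, and $x_{k+1}[I]=T_{s_{k+1}}x_k[I]$. If $k$ is neither busy nor disturbed, then $x_k[I]$ has no active site and equals $x_{k+1}[I]$. Thus each choice of $s_1,\dots,s_T$ contributing to the left side of~\eqref{eq: record} contributes at least as much to $N^T(v,x[I])$. This entry is at most $\|N\|^T$, proving~\eqref{eq: record}. Summing over $v$ and applying Jensen's inequality gives~\eqref{eq: capacity}.
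\end{proof}

\subsection{The density of active sites}
Let $a(n)$ be the largest number of active sites that a point of $X$ has in an interval of length $n$.

\begin{lemma}\label{lem: density}
We have $a(n)=o(n)$.
\end{lemma}

\begin{proof}
If not, there is an ergodic $\sigma$-invariant probability measure $\rho$ with $\rho(K_0)>0$. Let $x$ have law $\rho$, independently of the walk, and let $\rho_k$ be the law of $x_k$. Every limit point of $T^{-1}\sum_{k<T}\rho_k$ is $\sigma$-invariant and stationary. By Lemma~\ref{lem: stationary} and~\eqref{eq: star}, it gives no mass to $K_0$. Hence, uniformly in the interval $I$,
\[
\E D\le(4w+2)\sum_{k<T}\rho_k(K_0)=o(T).
\]

Take $I=[1,L]$ and $T=CL$, where $C$ is an integer to be chosen. For large $L$, the point $x$ has an active site in $I$ with probability at least $1/2$. In that case $x_k$ has one in $[1-k,L+k]$, an interval covered by at most $3+2k/L$ translates of $I$. Since $\rho_k$ is $\sigma$-invariant, it follows that
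\[
\E(B+D)\ge\sum_{k<CL}\frac{L}{6L+4k}\ge\frac L4\log\Big(1+\frac{2C}3\Big).
\]
Substituting in~\eqref{eq: capacity}, dividing by $L$, and letting $L\to\infty$, we obtain
\[
\frac\alpha4\log\Big(1+\frac{2C}3\Big)\le\log|\Sigma|+|\Sigma|^2e^{-\beta}C .
\]
Letting $\beta\to\infty$ and then $C\to\infty$ gives a contradiction.
\end{proof}

\subsection{An infinite invariant measure}
Because active sites are sparse, applying an element of $\Gamma$ hardly changes the entropy of a typical long window. We use this to show that measures maximizing such entropies are nearly invariant.

\begin{lemma}\label{lem: measure}
Suppose that $K_0\ne\emptyset$. Let $L\ge1$ and $\Delta=\log(2L+1)+L\log|\Sigma|$. There is a $\sigma$-finite, $\Gamma$-invariant measure $m$, concentrated on $\Gamma K_L$, with $m(K_L)=1$ and $m(K_0)\ge e^{-\Delta}$.
\end{lemma}

\begin{proof}
Let $\rho_N$ maximize the continuous function
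\[
\Phi_N(\rho)=\frac1N\sum_{n=N+1}^{2N}H_\rho(\CP_{[-n,n]})
\]
over the probability measures on $K_L$. Let $\rho'$ be another such measure, let $0<p<1$, and let $\CQ$ be a partition coarser than $\CP_{[-N,N]}$. Toss a coin and sample from $\rho'$ with probability $p$ and from $\rho_N$ otherwise. Write $\mathrm I_\CQ$ for the mutual information between the coin and the atom of $\CQ$ containing the sample. Mutual information increases under refinement, and so
\[
\mathrm I_\CQ\le\Phi_N\big((1-p)\rho_N+p\rho'\big)-(1-p)\Phi_N(\rho_N)-p\Phi_N(\rho').
\]
By maximality,
\begin{equation}\label{eq: maximal}
\mathrm I_\CQ\le p\big(\Phi_N(\rho_N)-\Phi_N(\rho')\big).
\end{equation}

First let $\rho'$ be the image of $\rho_N$ under $x\mapsto\sigma^{j}x$, where $j=j(x)$ is the least active site in $[-L,L]$. The word $x[-n,n]$ is determined by $(\sigma^jx)[-n,n]$, the value of $j$, and at most $L$ more letters. Thus $\Phi_N(\rho_N)-\Phi_N(\rho')\le\Delta$. Take $\CQ=\{K_0,X\setminus K_0\}$. Since $\rho'(K_0)=1$, writing mutual information as an average of relative entropies gives
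\[
\mathrm I_\CQ\ge-p\log\big(p+(1-p)\rho_N(K_0)\big).
\]
Letting $p\to0$ in~\eqref{eq: maximal}, we conclude that $\rho_N(K_0)\ge e^{-\Delta}$.

Next suppose that $U$ and $gU$ are disjoint clopen subsets of $K_L$, where $g\in\Gamma$. Let $\tau$ be the involution of $K_L$ equal to $g$ on $U$, to $g^{-1}$ on $gU$, and to the identity elsewhere. Choose $r$ such that $g\in S^r$ and membership in $U$ and $gU$ is determined by the coordinates in $[-r,r]$. For $n>r$, the word $(\tau x)[-n,n]$ determines $x[-n+r,n-r]$. By Lemma~\ref{lem: active}, the other $2r$ letters of $x[-n,n]$ agree with those of $\tau x$, unless $x$ has an active site within distance $2r$ of $n$ or $-n$. Let $\delta_n$ be the $\rho_N$-measure of this exceptional event. Then
\[
H_{\rho_N}(\CP_{[-n,n]})-H_{\tau\rho_N}(\CP_{[-n,n]})\le H(\delta_n,1-\delta_n)+2r\delta_n\log|\Sigma| .
\]
The right side is concave in $\delta_n$, and Lemma~\ref{lem: density} gives
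\[
\sum_{n=N+1}^{2N}\delta_n\le2(4r+1)\,a(N+4r)=o(N).
\]
Thus $\Phi_N(\rho_N)-\Phi_N(\tau\rho_N)\to0$. By~\eqref{eq: maximal} with $p=1/2$ and Pinsker's inequality, $\rho_N-\tau\rho_N$ tends to zero on every clopen set.

Let $\rho$ be a limit point of the $\rho_N$. Then $\rho(K_0)\ge e^{-\Delta}$, and $\rho$ is invariant under every such involution. It follows that $\rho(gY)=\rho(Y)$ whenever $Y$ and $gY$ are Borel subsets of $K_L$. Indeed, the points of $Y$ not fixed by $g$ can be divided into countably many pieces, each contained in a set $U$ as above. Hence the measures $g\rho$ on the sets $gK_L$ agree on overlaps, and together they define the required measure $m$.
\end{proof}

\subsection{Triviality of the action}

\begin{thm}\label{thm: sparse}
Suppose that a Kazhdan group $\Gamma$ acts on a shift $X$, and that every $\Gamma$-invariant probability measure is concentrated on the fixed points of $\Gamma$. Then the action is trivial.
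\end{thm}

\begin{proof}
After recoding, the assumptions of this section hold. Suppose that the action is not trivial, so that $K_0\neq\emptyset$. Let $L$ be large and let $m$ be given by Lemma~\ref{lem: measure}. The set $\Gamma K_L$ contains no fixed point, and so $L^2(m)$ has no nonzero invariant vector.

We first show that the walk leaves a predictable word in $[-L,L]$. Let $\{e_u\}$ be an orthonormal basis indexed by the words of length $2L+1$, and set $\phi(x)=e_{x[-L,L]}$. For $s\in S$, the function $\phi\circ s-\phi$ vanishes off $K_L$, and so its norm in $L^2(m)$ is at most $\sqrt2$. Thus $g\mapsto\phi\circ g^{-1}-\phi$ is a cocycle of square integrable functions. By Delorme's Theorem, there is a square integrable $f$ such that $\phi-f$ is $\Gamma$-invariant, and~\eqref{eq: T} gives $\|f\|^2\le2/\kappa^2$.

Let $v(x)$ be the word whose basis vector is closest to $\phi(x)-f(x)$, with ties broken by a fixed order. Then $v$ is $\Gamma$-invariant almost everywhere. On the set $Y=\{x\colon x[-L,L]\ne v(x)\}$ we have $|f|\ge1/\sqrt2$, and so $m(Y)\le4/\kappa^2$. Therefore
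\[
\frac1{m(K_0)}\int_{K_0}\PP(x_T\in Y)\,dm(x)\le\theta^T\sqrt{\frac{m(Y)}{m(K_0)}}\le\frac2\kappa\,\theta^Te^{\Delta/2}.
\]
Since $\Delta=O(L)$, there is a positive integer $C$, independent of $L$, such that this is less than $1/2$ for $T=CL$. Hence there exist $x\in K_0$ and a word $v$ with
\begin{equation}\label{eq: no record}
\PP\big(x_T[-L,L]=v\big)\ge1/2 .
\end{equation}

We now compare this with Lemma~\ref{lem: record}. A given time is disturbed for at most $2(2w+1)\,a(L+2w)$ of the intervals $[-n,n]$ with $L/2<n\le L$. By Lemma~\ref{lem: density}, one of these intervals $I$ has $\E D=o(L)$. The origin is active in $x$, and so $x_k$ has an active site in $I$ for all $k<n$. Thus $B+D\ge L/2$. By~\eqref{eq: no record} and Markov's inequality, with probability at least $1/4$ we have both $x_T[I]=v[I]$ and $D\le4\,\E D$. So for each fixed $\beta$, inequality~\eqref{eq: record} gives
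\[
\tfrac14\exp\big(\alpha L/2-o(L)\big)\le\exp\big(|\Sigma|^2e^{-\beta}CL\big).
\]
Choosing $\beta$ with $|\Sigma|^2e^{-\beta}C<\alpha/2$ and letting $L\to\infty$, we have a contradiction.
\end{proof}

\section{Asymptotic spread and entropy}\label{sec:entropy}

The measure provided by Theorem~\ref{thm: sparse} could be carried by a finite orbit. We next show that either there is a measure with positive entropy, or a single subgroup of finite index acts trivially on the supports of all invariant measures.

\subsection{Two rigidity lemmas}
Let $\Gamma$ be a group with generating set $S$ and Kazhdan constant $\kappa$, acting on $X$ so that the elements of $S$ have range at most $1$. Let $r_0$ be the least positive integer with $(1+\kappa^2/4)^{r_0}>2(2r_0+1)$, and set
\[
\varepsilon=\frac1{2(2r_0+1)},\qquad\delta=\frac{\kappa^2\varepsilon}{1600}.
\]
These constants depend only on $\kappa$. In this section, \emph{ergodic} means a $\Gamma$-invariant probability measure that is ergodic for $\Gamma$.

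\begin{lemma}\label{lem: isolation}
Let $\lambda$ be an ergodic measure on $X\times X$, and let $D_i$ be the set of pairs $(x,y)$ with $x[i]\ne y[i]$. If $\lambda(D_i)\le\varepsilon$ for all $i$, then $\lambda$ is concentrated on the diagonal.
\end{lemma}

\begin{proof}
Suppose that $p=\sup_i\lambda(D_i)>0$, and choose $j$ with $\lambda(D_j)>p/2$. Let $E_r=\bigcup_{|i-j|\le r}D_i$. Then $sE_r\subset E_{r+1}$ for $s\in S$, and $\lambda(E_r)\le(2r+1)p\le1/2$ for $r\le r_0$. For such $r$, applying~\eqref{eq: T} to the indicator of $E_r$ gives
\[
\tfrac12\kappa^2\lambda(E_r)\le\max_{s\in S}\lambda(sE_r\triangle E_r)\le2\big(\lambda(E_{r+1})-\lambda(E_r)\big).
\]
Thus $\lambda(E_{r_0})\ge(1+\kappa^2/4)^{r_0}p/2>(2r_0+1)p$, a contradiction.
\end{proof}

The next lemma uses the familiar device of applying property (T) to a kernel on $X\times X$.

\begin{lemma}\label{lem: partition}
Let $\nu$ be ergodic, and let $\CQ$ be a finite partition with $H_\nu(s^{-1}\CQ\mid\CQ)\le\delta$ for all $s\in S$. Then there are a set $G$ with $\nu(G)\ge1-\varepsilon/2$ and a partition of $X$ into fewer than $2|\CQ|$ sets, permuted by $\Gamma$ modulo null sets, each of which meets $G$ inside a single atom of $\CQ$.
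\end{lemma}

\begin{proof}
Let $k=\sum_{Q\in\CQ}\nu(Q)^{-1/2}\one_{Q\times Q}$, omitting null atoms. This is a unit vector in $L^2(\nu\times\nu)$. The partitions $\CQ$ and $s^{-1}\CQ$ have equal entropy, and so Jensen's inequality gives
\[
\langle k\circ s,k\rangle=\sum_{Q\in\CQ,\ Q'\in s^{-1}\CQ}\nu(Q\cap Q')\frac{\nu(Q\cap Q')}{\sqrt{\nu(Q)\nu(Q')}}\ge e^{-H_\nu(s^{-1}\CQ\mid\CQ)}.
\]
Thus $\|k\circ s-k\|^2\le2\delta$, and there is an invariant $\bar k$ with $\|k-\bar k\|^2\le2\delta/\kappa^2$. Define an invariant pseudometric by
\[
d(x,y)=\|\bar k(x,\cdot)-\bar k(y,\cdot)\|_{L^2(\nu)} .
\]
By ergodicity, after discarding an invariant null set, the measure $V(r)$ of a closed ball of rational radius $r$ does not depend on its center.

Let $G$ be the set of $x$ with $\|k(x,\cdot)-\bar k(x,\cdot)\|\le1/20$. Its complement has measure at most $800\delta/\kappa^2=\varepsilon/2$. The distinct vectors $k(x,\cdot)$ are orthonormal. So for $x,y\in G$, we have $d(x,y)\le1/10$ if they lie in the same atom of $\CQ$, and $d(x,y)>1$ otherwise. Choose a point of $G$ in each of the $j$ atoms meeting $G$. The balls of radius $1/2$ about these points are disjoint, and those of radius $1/10$ cover $G$. Hence
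\[
jV(1/2)\le1<2\nu(G)\le2jV(1/10).
\]

It follows that no two points have distance in $(1/5,2/5]$, since otherwise a ball of radius $1/2$ would contain two disjoint balls of radius $1/10$. Thus $d(x,y)\le1/5$ is an invariant equivalence relation. Each class has measure at least $V(1/10)>1/(2j)$, and the classes form the required partition.
\end{proof}

\subsection{The entropy inequality}

\begin{thm}\label{thm: main}
Let $(X,\sigma)$ be a shift and let $\Gamma$ be an infinite subgroup of $\Aut(X)$ with property (T). Let $S$ be a generating set with Kazhdan constant $\kappa$. Then there is a probability measure $\mu$, invariant under $\Gamma$ and $\sigma$, such that $\mu$-almost every $\Gamma$-orbit is infinite and
\[
A(S)\,h_\mu(\sigma)\ge c(\kappa),
\]
where $c(\kappa)=\delta/2>0$ depends only on $\kappa$.
\end{thm}

\begin{proof}
Assume first that the elements of $S$ have range at most $1$. Set $\CP_i^n=\bigvee_{g\in S^n}g^{-1}\CP_i$. Call a site $i$ \emph{weak} for an ergodic measure $\nu$ if, for some $n\ge0$,
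\begin{equation}\label{eq: weak}
H_\nu(\CP_i^{n+1})-H_\nu(\CP_i^n)<\delta/2 .
\end{equation}
We claim that some ergodic measure has no weak site.

Suppose not. Condition~\eqref{eq: weak} is open in $\nu$, and the set of ergodic measures is compact and invariant under $\sigma$. So there is $N$ such that for every ergodic $\nu$, every interval of length $N$ contains a site satisfying~\eqref{eq: weak} with $n\le N$. Let $\Lambda$ be the intersection of all subgroups of $\Gamma$ of index at most $2|\Sigma|^{4N+1}$. Since $\Gamma$ is finitely generated, $\Lambda$ is normal and has finite index.

Fix an ergodic $\nu$ and a site $j$. Choose sites $i\in[j-N,j)$ and $i'\in(j,j+N]$ satisfying~\eqref{eq: weak} with $n,n'\le N$, respectively, and let
\[
\CQ=\CP_i^n\vee\CP_{[i,i']}\vee\CP_{i'}^{n'} .
\]
Then $|\CQ|\le|\Sigma|^{4N+1}$. For $i<l<i'$ and $s\in S$, the partition $s^{-1}\CP_l$ is coarser than $\CP_{[i,i']}$. Therefore
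\[
H_\nu(s^{-1}\CQ\mid\CQ)\le H_\nu(\CP_i^{n+1}\mid\CP_i^n)+H_\nu(\CP_{i'}^{n'+1}\mid\CP_{i'}^{n'})<\delta .
\]
The group $\Lambda$ preserves each set in the partition given by Lemma~\ref{lem: partition}. Hence there is a $\Lambda$-invariant function $f_j$ such that $x[j]=f_j(x)$ outside a set of measure at most $\varepsilon/2$.

Modulo $\nu$-null sets, the $\Lambda$-invariant sets form a finite algebra whose atoms $C$ are permuted by $\Gamma$. Consider the $\Gamma$-invariant probability measure
\[
\lambda=\sum_C\nu(C)^{-1}\,\nu|_C\times\nu|_C .
\]
Almost every ergodic component of $\lambda$ has both marginals equal to $\nu$ and is concentrated on pairs with $f_j(x)=f_j(y)$ for all $j$. Such a component gives each $D_j$ measure at most $\varepsilon$. By Lemma~\ref{lem: isolation}, $\lambda$ is concentrated on the diagonal. So each $\nu|_C$ is a point mass, and $\nu$ is concentrated on fixed points of $\Lambda$.

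By ergodic decomposition, the same holds for every $\Gamma$-invariant probability measure. It then holds for every $\Lambda$-invariant probability measure, as we see by averaging over $\Gamma/\Lambda$. Theorem~\ref{thm: sparse}, applied to the Kazhdan group $\Lambda$, shows that $\Lambda$ is trivial. As $\Gamma$ is infinite, this is a contradiction and the claim follows.

The ergodic measures with no weak site thus form a nonempty compact set that is invariant under $\sigma$. Each of them satisfies $H_\nu(\CP_0^n)\ge\delta n/2$. In particular it is not carried by a finite orbit, and so by ergodicity almost every orbit is infinite. Choose a $\sigma$-invariant probability measure on this compact set, and let $\mu$ be its barycenter. Then $\mu$ is invariant under $\Gamma$ and $\sigma$, and almost every $\Gamma$-orbit is infinite. By concavity of entropy and the definition of $\ell(n,S)$,
\[
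\delta n/2\le H_\mu(\CP_0^n)\le H_\mu(\ell(n,S))=A(S)h_\mu(\sigma)\,n+o(n),
\]
which gives the inequality.

In general, apply this argument to the recoded shift $(X,\sigma^R)$. We obtain a measure $\mu_0$ invariant under $\Gamma$ and $\sigma^R$. Recoding divides the asymptotic spread by $R$, and $\mu=R^{-1}\sum_{0\le j<R}\sigma^j\mu_0$ has $h_\mu(\sigma)=h_{\mu_0}(\sigma^R)/R$. So $\mu$ has the required properties.
\end{proof}

\subsection{Obstructions to embedding}\label{sec:consequences}

\begin{cor}\label{cor: zero}
If $h_{\topo}(\sigma)=0$, then every homomorphism from a Kazhdan group to $\Aut(X)$ has finite image. This applies to every lattice in a connected simple Lie group with finite center and real rank at least two, and to every lattice in $\mathrm{Sp}(n,1)$ with $n\ge2$.
\end{cor}

\begin{proof}
The image has property (T), and $h_\mu(\sigma)=0$ for every invariant measure $\mu$. The lattices listed have property (T) (see~\cite{BHV}).
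\end{proof}

\begin{ex}\label{ex: linear}
The group $\SL(3,\F_2[t])$ is a lattice in $\SL(3,\F_2((t^{-1})))$ and so has property (T). Letting $t$ act as the shift gives a faithful action on the full shift $(\F_2^3)^\Z$. Thus the entropy hypothesis in Corollary~\ref{cor: zero} is needed. Moreover, any shift whose automorphism group contains that of this full shift has positive entropy. The corresponding conclusion in~\cite{CS} is that the lower entropy dimension is at least $1/4$.
\end{ex}

\begin{cor}\label{cor: center}
For any shift $X$, the group of automorphisms that fix almost every point for every $\sigma$-invariant probability measure has no infinite Kazhdan subgroup.
\end{cor}

This is immediate from Theorem~\ref{thm: main}. It applies to the groups of reversible one dimensional Turing machines of Barbieri, Kari, and Salo~\cite{BKS}. These act faithfully on the shift of tapes with at most one head, and they fix the tapes with no head, which carry all invariant measures. For machines that never write, the conclusion follows from work of Juschenko and de la Salle~\cite{JS} on permutations of bounded displacement. Their argument uses subexponential growth of orbits, which fails for general machines.

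\section{Sofic approximations}\label{sec:sofic}

A group $G$ is \emph{sofic} if for every finite $F\subset G$ and $\eta>0$, there are a nonempty finite set $\Omega$ and permutations $\pi_s$ of $\Omega$, $s\in F$, with the following properties. If $s,s',ss'\in F$, then $\pi_s\pi_{s'}$ and $\pi_{ss'}$ differ on at most $\eta|\Omega|$ points, and if $s\ne e$, then $\pi_s$ fixes at most $\eta|\Omega|$ points.

When periodic points are dense, $\Aut(X)$ is residually finite, as in~\cite{BLR}. A general shift may have no periodic points. We instead close long words into loops, and show that automorphisms nearly preserve a suitable measure on these loops.

\subsection{Loops}
A \emph{loop} is a pair $(L,p)$ with $L\ge1$ and $p\in\Sigma^\Z$ satisfying $\sigma^Lp=p$. It is \emph{$n$-legal} if all subwords of $p$ of length $n$ lie in $\CL(X)$. If $g$ has range at most $r$ and $n>2r$, then the block code of $g$ takes an $n$-legal loop $(L,p)$ to an $(n-2r)$-legal loop $(L,gp)$. If $g'$ has range at most $r'$ and $n>2r+2r'$, then $g'(gp)=(g'g)p$.

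Fix a finite symmetric set $F\subset\Aut(X)$ containing $e$, whose elements have range at most $r\geq1$ and preserve a $\sigma$-invariant probability measure $\mu$. Write $h=h_\mu(\sigma)$, and write $\mu\langle u\rangle$ for the measure of the cylinder defined by a word $u$. Let $K\ge3$ be an integer, let $t=Kr$, and let $M_0\ge4t$.

Choose $x$ with law $\mu$ and, independently, choose $M$ uniformly in $\{M_0+1,\dots,2M_0\}$. Let $L$ be the $M$th positive integer $n$ for which $x[n,n+4t)=x[0,4t)$. First return maps preserve $\mu$, and so $\sigma^Lx$ has law $\mu$. By Kac's formula, $\E L<\infty$.

Let $p$ be the sequence of period $L$ that agrees with $x$ on $[0,L)$. It agrees with $x$ on $[0,L+4t)$ and so is $4t$-legal. Let $\rho_0$ be the law of the loop $(L,p)$. The loop determines, and is determined by, $M$ and $x[0,L+4t)$. Hence
\begin{equation}\label{eq: loop entropy}
H(\rho_0)=\log M_0-\E\log\mu\langle x[0,L+4t)\rangle,
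\end{equation}
and this is finite since $\E L<\infty$. For $0\le k<K$, define $\rho_{k+1}=|F|^{-1}\sum_{s\in F}s\rho_k$. These measures are carried by $2t$-legal loops, on which each $s\in F$ is injective.

\begin{lemma}\label{lem: loops}
If $M_0$ is sufficiently large in terms of $K$, then
\[
H(\rho_K)-H(\rho_0)\le o(K)\quad\text{as }K\to\infty.
\]
\end{lemma}

\begin{proof}
For any loop $(L,p')$, let $M'$ be the number of $n\in[1,L]$ with $p'[n+t,n+3t)=p'[t,3t)$. Give this loop the weight
\[
\omega(L,p')=q(M')\,\mu\langle p'[t,L+3t)\rangle,
\]
where $q(m)=m^{-1}(1+\log(m/M_0))^{-2}$ for $m>M_0$ and $q(m)=0$ otherwise. Distinct loops with the same value of $M'$ define disjoint cylinders, and $\sum_mq(m)\le1$. So $\omega$ has total mass at most $1$, and therefore $H(\rho_K)\le-\int\log\omega\,d\rho_K$. Since $\rho_K$ is an average of the measures $g\rho_0$ with $g\in F^K$, it suffices to bound $-\E\log\omega(L,gp)$ for each such $g$.

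Both $g$ and $g^{-1}$ have range at most $t$. Let $y=gx$, so that $gp$ agrees with $y$ on $[t,L+3t)$. We estimate the two factors of $\omega(L,gp)$ separately.

The word $u=x[0,4t)$ determines $v=y[t,3t)$, and so $M'\ge M$. By Kac's formula and the invariance of $\mu$ under $g$, the expected number of occurrences of $v$ in $y$ during one return of $u$ in $x$ is at most $\mu\langle v\rangle/\mu\langle u\rangle$. Jensen's inequality, conditioned on $u$ and $M$, gives
\[
\E\log(M'/M_0)\le b,\quad\text{where }b=H_\mu(4t)-H_\mu(2t)+\log2=2th+o(t).
\]
A second application of Jensen's inequality gives
\begin{equation}\label{eq: q}
-\E\log q(M')\le\log M_0+b+2\log(1+b)=\log M_0+2th+o(t).
\end{equation}

For $n\ge4t$, set
\[
J_n(x)=\log\frac{\mu\langle y[t,n-t)\rangle}{\mu\langle x[0,n)\rangle}.
\]
This is the information function of $\CP_{[0,n)}$ given $g^{-1}\CP_{[t,n-t)}$, and its integral is $H_\mu(n)-H_\mu(n-2t)$, which tends to $2th$. The bounds on the ranges imply that
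\[
g^{-1}\CP_{[t,n-t)}\vee\CP_{[0,2t)}=\CP_{[0,n-2t)}\vee g^{-1}\CP_{[n-3t,n-t)} .
\]
So by the chain rule, $J_n=J_n'+J_n''\circ\sigma^n$. Here $J_n'$ is the information function of $\CP_{[0,2t)}$ given $g^{-1}\CP_{[t,n-t)}$, and $J_n''$ is that of $\CP_{[-2t,0)}$ given $\CP_{[-n,-2t)}\vee g^{-1}\CP_{[-3t,-t)}$.

In both cases the conditioning partitions increase with $n$. Thus these nonnegative functions converge almost everywhere and in $L^1$, and the integrals of the two limits add to $2th$. Since $L\ge M_0$ and $\sigma^{L+4t}x$ has law $\mu$,
\[
\E J_{L+4t}(x)\ge\int\inf_{n\ge M_0}J_n'\,d\mu+\int\inf_{n\ge M_0}J_n''\,d\mu .
\]
By monotone convergence, this is at least $2th-1$ for all $g\in F^K$ once $M_0$ is large. Combining this with~\eqref{eq: loop entropy} and~\eqref{eq: q}, we obtain $-\E\log\omega(L,gp)\le H(\rho_0)+o(t)$, as required.
\end{proof}

\subsection{Soficity}

\begin{thm}\label{thm: sofic}
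If $G\le\Aut(X)$ preserves a $\sigma$-invariant probability measure $\mu$ of full support, then $G$ is sofic.
\end{thm}

\begin{proof}
We can assume that the given finite set $F\subset G$ is symmetric and contains $e$. Since $\mu$ has full support, there is $\gamma>0$ such that $\mu\{x\colon sx\ne x\}\ge2\gamma$ for all $s\in F\setminus\{e\}$.

By Lemma~\ref{lem: loops}, some $k<K$ satisfies $H(\rho_{k+1})-H(\rho_k)\le o(1)$. As the elements of $F$ are injective on the support of $\rho_k$, this difference is the mutual information between a uniform $s\in F$ and a loop with law $s\rho_k$. Since $e\in F$, Pinsker's inequality gives
\begin{equation}\label{eq: almost}
\max_{s\in F}\|s\rho_k-\rho_k\|_1=o(1)\quad\text{as }K\to\infty.
\end{equation}

Let $g\in F^{K-1}$ and $s\in F\setminus\{e\}$. With probability at least $2\gamma$ we have $sgx\ne gx$, and then by Poincar\'e recurrence these points almost surely differ at arbitrarily large sites. If $M_0$ is large, then for all such $g$ and $s$ they differ in $[t,M_0]$ with probability at least $\gamma$. On this interval they agree with $sgp$ and $gp$, respectively. So each $s\ne e$ moves a set of loops of $\rho_k$-measure at least $\gamma$.

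Let $\eta>0$, and let $F$ act diagonally on $j$-tuples of loops, with the measure $\rho=\rho_k^{\otimes j}$. Let $Z$ be the set of tuples in its support fixed by some $s\in F\setminus\{e\}$, so that $\rho(Z)\le|F|(1-\gamma)^j$. Choosing $j$ large, and then $K$ and $M_0$ large, we obtain from~\eqref{eq: almost} that
\[
\rho(Z)+\sum_{s\in F}\|s\rho-\rho\|_1<\eta/3 .
\]
Write $\rho=\int_0^\infty\one_{\Omega_a}\,da$, where $\Omega_a$ is the finite set of tuples of mass greater than $a$. The left side above is the integral of the corresponding expression for $\one_{\Omega_a}$. So some $\Omega=\Omega_a$ satisfies
\[
|\Omega\cap Z|+\sum_{s\in F}|s\Omega\triangle\Omega|<\eta|\Omega|/3 .
\]
Let $\pi_s$ be any permutation of $\Omega$ that agrees with $s$ wherever $s$ takes values in $\Omega$. Since $s(s'p)=(ss')p$ for $2t$-legal loops, these permutations have the required properties.
\end{proof}

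\begin{cor}\label{cor: minimal}
The automorphism group of every minimal shift is sofic.
\end{cor}

\begin{proof}
It suffices to consider a subgroup with a finite generating set $S$. After recoding, the operator $|S|^{-1}\sum_{s\in S}s$ has a fixed point among the $\sigma^R$-invariant probability measures. By Lemma~\ref{lem: stationary}, this measure is invariant under the subgroup. Averaging its images under $\sigma^j$, $0\le j<R$, makes it $\sigma$-invariant, and it then has full support by minimality.
\end{proof}

\begin{cor}\label{cor: quotient}
For any shift $X$, every infinite Kazhdan subgroup of $\Aut(X)$ has an infinite sofic quotient.
\end{cor}

\begin{proof}
Let $Y$ be the support of the measure given by Theorem~\ref{thm: main}. The image of the subgroup in $\Aut(Y)$ is infinite, and it is sofic by Theorem~\ref{thm: sofic}.
\end{proof}

In this corollary, sofic cannot be replaced by residually finite.

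\begin{ex}
Let $Y$ be an infinite minimal shift. The ring $\mathcal R=C(Y,\F_2)\rtimes\Z$ is infinite, finitely generated, and simple (see~\cite{N}). By the theorem of Ershov and Jaikin-Zapirain~\cite{EJ}, the group $\EL_3(\mathcal R)$ generated by the elementary matrices $e_{ij}(a)$ has property (T). Given a normal subgroup of finite index, the set of $a$ for which it contains $e_{12}(a)$ is a nonzero ideal. Hence $\EL_3(\mathcal R)$ has no nontrivial finite quotient.

Each $y\in Y$ makes $\F_2^\Z$ an $\mathcal R$-module, with $\Z$ acting by the shift and $(fz)[n]=f(\sigma^ny)z[n]$ for $f\in C(Y,\F_2)$. This defines a nontrivial action of $\EL_3(\mathcal R)$ by automorphisms of the shift $Y\times(\F_2^3)^\Z$.
\end{ex}

By the theorem of Stuck and Zimmer~\cite{SZ}, a probability measure preserving action of $\SL(3,\Z)$ with infinite orbits is essentially free. So Theorem~\ref{thm: main} reduces the embedding problem for this group to the first question below. We are not able to answer either one.

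\begin{question}
Does $\SL(3,\Z)$ act on some shift, preserving a $\sigma$-invariant measure of positive entropy for which the action is essentially free?
\end{question}

\begin{question}
Can the automorphism group of a minimal shift of positive entropy contain an infinite Kazhdan group?
\end{question}

\end{document}
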